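\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\pa{\partial}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\les{\lesssim}
\def\lep{\lessapprox}
\def\cF{\mathcal{F}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\bk{\mathbf{k}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Stability of plane waves for the Maxwell-Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of the massless Maxwell-Klein-Gordon equations in $\mathbb{R}^{3+1}$ are known to decay when the data have finite weighted energy. We consider instead data close to an electromagnetic plane wave pulse, which has infinite energy and does not decay in time. We prove that every such pulse, whatever its amplitude and polarization, is asymptotically stable under localized perturbations that are small in the scalar field. The perturbation of the Maxwell field may be large. The energy of the perturbation grows at most like $\log t$, and this rate is attained for pulses with nonzero mean.
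\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of a massless charged scalar field that is overtaken by a strong electromagnetic plane wave. Given a real $1$-form $A$ on $\mathbb{R}^{3+1}$, write $D=\pa+iA$ and $F=dA$. The Maxwell-Klein-Gordon system for $A$ and a complex function $\phi$ is
\begin{equation}\label{MKG}\tag{MKG}
\pa^\beta F_{\alpha\beta}=J_\alpha:=\Im(\phi\,\overline{D_\alpha\phi}),\qquad \Box_A\phi:=D^\alpha D_\alpha\phi=0 .
\end{equation}
It is invariant under the gauge transformations $(A,\phi)\mapsto(A+d\Theta,e^{-i\Theta}\phi)$. We use coordinates $(t,y)$ with $y=(y',y_3)$ and $r=|y|$, and put
\[
p=\frac{t-y_3}{\sqrt2},\qquad q=\frac{t+y_3}{\sqrt2}.
\]
Every Schwartz function $f:\mathbb{R}\to\mathbb{R}^2$ defines a solution
\[
\phi=0,\qquad \bar A=(y'\cdot f(p))\,dp,\qquad \bar F=f_k(p)\,dy^k\wedge dp,
\]
the \textsl{plane wave pulse} with profile $f$. Since Volkov \cite{V}, these fields have been the standard model of an intense laser; see \cite{BK}, \cite{DP}. We ask whether they are stable once the back reaction of the charged field is included.

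\bigskip

Smooth solutions of \eqref{MKG} exist for all time by the theorem of Eardley-Moncrief \cite{EM}, which Klainerman-Machedon \cite{KM} extended to the energy space. Decay for small charged data was proved by Lindblad-Sterbenz \cite{LS}; see also \cite{BMS}. Yang \cite{Y} removed the smallness of the Maxwell field. Yang-Yu \cite{YY} and Wei-Yang-Yu \cite{WYY} then treated general large data, and Fang-Wang-Yang \cite{FWY} allowed a large Maxwell field in the massive system. All these decay results assume finite weighted energy, so none applies near $\bar F$.

Plane waves have been shown to be stable for the membrane equation by Abbrescia-Wong \cite{AW} and Liu-Zhou \cite{LZ}. The closest result to ours is that of Anderson-Zbarsky \cite{AZ} on semilinear systems with the null condition. Their linearized equation reduces to $\Box w=M_k(p)\pa_{y^k}w$, with $k=1,2$. They prove nonlinear stability when $M_k=0$, and linear growth like $e^{c\sqrt t}$ when a real combination of the $M_k$ has an eigenvalue with nonzero real part. In a suitable gauge, the linearization of \eqref{MKG} at $\bar A$ contains
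\[
\Box\phi+2i\,a_0(p)\cdot\pa_{y'}\phi-|a_0(p)|^2\phi=0,\qquad a_0'=-f .
\]
Here the transverse terms are present and have imaginary eigenvalues, so neither alternative applies. To our knowledge the nonlinear stability of $\bar F$ has remained open.

\bigskip

We call smooth initial data satisfying the constraint equations a \textsl{localized perturbation} of the plane wave if, for $|y|\ge1$, the scalar data $\phi_0=\phi(0)$ and $\phi_1=D_t\phi(0)$ vanish and $F-\bar F$ is a Coulomb field $q_0r^{-2}dt\wedge dr$. The charge $q_0$ need not be zero. For an absolute constant $n_0$, fixed in Section \ref{sec:prelim}, set
\[
\cM=\|(F-\bar F)(0)\|_{H^{n_0}(\mathbb{R}^3)},\qquad
\ep=\sum_{k\le n_0}\|D_y^k\phi_0\|_{L^2}+\|D_y^k\phi_1\|_{L^2}.
\]
Such data have a global smooth solution. This follows from \cite{EM} and finite speed of propagation, after cutting off the plane wave outside large balls. For $|y|\ge1+|t|$ we have $\phi=0$, and $F-\bar F$ is still the Coulomb field. The energy of the perturbation is
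\[
\cE(t)=\int_{\mathbb{R}^3}|F-\bar F|^2+|D\phi|^2\,dy ,
\]
where $|F|^2$ is the sum of the squares of the electric and magnetic fields.

\begin{thm}\label{thm:main}
Let $f$ be a Schwartz profile and $\delta=\frac1{50}$. There are $\ep_0>0$ and $C$, depending only on $f$ and on an upper bound for $\cM$, such that the following holds for every localized perturbation with $\ep\le\ep_0$. For $t\ge0$ and $|y|\le1+t$, put
\[
p_+=2+t-y_3,\qquad v_+=(1+t)(2+t-|y|)/p_+ .
\]
Then
\begin{equation}\label{eq:main}
|\phi|\le C\ep\,p_+^{-1}v_+^{-\frac12-\delta},\qquad |D\phi|\le C\ep\,p_+^{-1}v_+^{-\delta},\qquad |F-\bar F|\le C\,p_+^{-1}v_+^{-\delta}.
\end{equation}
In particular, uniformly in $y\in\mathbb{R}^3$,
\[
|\phi|\le C\ep(1+t)^{-\frac12-\delta},\qquad |D\phi|+|F-\bar F|\le C(1+t)^{-\delta}.
\]
Moreover $\cE(t)\le C\big(\cE(0)+\ep^2\log(2+t)\big)$.
\end{thm}

The logarithm cannot be removed.

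\begin{thm}\label{thm:log}
Let $f\in C_c^\infty((1,\infty);\mathbb{R}^2)$ with $\int f\,dp\ne0$, and let $\varphi$ be smooth and supported in the unit ball, with $\int\varphi\,dy\neq0$. Take the data $A=\bar A$, $F=\bar F$, $\phi_0=0$, $\phi_1=\epsilon\varphi$. There is $c>0$ such that, for every sufficiently small $\epsilon>0$, we have $\cE(t)\ge c\,\epsilon^2\log t$ for all large $t$.
\end{thm}

\begin{remark}
Outside any fixed conical neighborhood of the direction of the pulse, \eqref{eq:main} gives the rate $t^{-1}$ of free waves. The exponent $\delta$ only matters near that direction, and we do not claim that it is optimal. For the linearized scalar field, Proposition \ref{prop:source} gives the uniform rate $t^{-3/4+}$.
\end{remark}

\begin{remark}
By finite speed of propagation, Theorem \ref{thm:main} also applies to any smooth profile, for instance a periodic one, in each region $p\le p_*$. The constants then depend on $p_*$.
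\end{remark}

The difficulty can be seen on classical particles. A massless particle moving at a small angle $\theta$ to the pulse is overtaken at time about $\theta^{-2}$, and is then accelerated to energy about $\theta^{-2}$. Thus new waves of ever higher frequency appear at every dyadic time, each with energy of order $\ep^2$. This is the origin of the logarithm. It also means that the Lorentz vector fields give no useful decay, and that the decay supplied by Strichartz estimates is exactly borderline for the nonlinear terms.

\bigskip

We first map the whole future of the data conformally into a slab $0\le u<1$, in which the background is again a plane wave. In the slab we use multipliers of Dafermos-Rodnianski type \cite{DR}. As in Yang \cite{Y}, the terms containing the large Maxwell field are handled by Gronwall's inequality in the retarded variable, here through a weight $e^{-u}$ (compare \cite{Al}), and the Maxwell perturbation is estimated from a bootstrap assumption on the current. Two further ingredients overcome the borderline. One is an energy estimate for the primitive of $\phi$ along the rays of the pulse, which controls $\phi$ in $L^2$. The other is a bound for the Volkov propagator that is uniform in the effective mass induced by the pulse. The first shows that sources at late times are weak, and the second shows that waves from early sources have dispersed.

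\bigskip

Section \ref{sec:prelim} contains the reduction to the slab and the formula for the propagator. Section \ref{sec:energy} proves the energy estimates, and Section \ref{sec:linear} the decay of linear solutions. In Section \ref{sec:boot} we close the bootstrap argument and prove both theorems.

\section{Preliminaries and notations}\label{sec:prelim}

We translate time so that the data are given at $t=5$. On $\{p>0\}$ define
\[
u=1-\frac1p,\qquad v=q-\frac{|y'|^2}{2p}=\frac{t^2-r^2}{2p},\qquad x=\frac{y'}{p}.
\]
The Minkowski metric equals $p^2(-2\,du\,dv+dx^2)$. From now on indices are raised with the flat metric $-2\,du\,dv+dx^2$, and $\Box=-2\pa_u\pa_v+\Delta_x$. We have $\bar A=p^3x\cdot f(p)\,du$, which is gauge equivalent to
\[
a(u)\cdot dx,\qquad a'(u)=-p^3f(p),\quad a(0)=0 .
\]
All derivatives of $a$ are bounded on $[0,1)$. (Conformal maps of Volkov solutions are also used in \cite{AIN}.) Write $\bar D$ for the covariant derivative of $a\cdot dx$, and
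\[
\nabla=\pa_x+ia(u),\qquad L=\bar D^\alpha\bar D_\alpha=-2\pa_u\pa_v+\nabla\cdot\nabla .
\]
All fields below are smooth and supported in
\[
\cC=\{u\ge0,\ v\ge1,\ |x|^2\le2(u+2)v\},
\]
a set which contains its own future. We write $L^{-1}$ and $\Box^{-1}$ for the retarded solution operators. All norms are restricted to $u\le u_*$, where $u_*\in[\frac12,1)$ is arbitrary. No constant will depend on $u_*$.

For $\la\ge1$ let $R_\la=\{\la^2/16\le v\le\la^2\}$. The \textsl{$\la$-frame} is the boosted coordinate system $(\la u,v/\la,x)$. In it, $R_\la\cap\cC$ has diameter $O(\la)$ and $\bar F=O(\la^{-1})$. Its coordinate derivatives and its time function are
\[
Z=(\la^{-1}\pa_u,\ \la\pa_v,\ \pa_x),\qquad s=\la u+v/\la ,
\]
and we set $\|w\|_{k,\la}=\sum_{|\bk|\le k}\|Z^{\bk}w\|_{L^2(R_\la)}$. On $R_\la$, tensors are measured by their components in the $\la$-frame. For a $1$-form $B$ we denote these components by
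\[
b=(\la^{-1}B_u,\ \la B_v,\ B_1,\ B_2).
\]
In mixed norms such as $L^\infty_uL^2$ or $L^1_vL^2$, the inner norm is over the remaining coordinates among $(u,v,x)$. In $L^2_sL^\infty$ and $L^\infty_sL^2$ it is over the level sets of $s$, with the Euclidean measure of the $\la$-frame.

A \textsl{symbol} on $R_\la$ is a function $c$ with $|Z^{\bk}c|\les\la^{-|\bk|}$ on $\cC$. Examples are $u$, $v/\la^2$ and $x/\la$. Given $\la$, sums over $\mu$ run over the numbers $2^{-l}\la\ge1$, $l\geq0$. We fix a partition of unity $\sum_\mu\chi_\mu(v)=1$ on $[1,\la^2]$, where $\chi_\mu$ is a symbol supported in $R_\mu$.

We fix a small absolute constant $\eta>0$ with $1/\eta$ an integer, and set $n=20/\eta$ and $n_0=n+20$. Constants in $\les$ may depend on $f$, $\cM$ and $\eta$. In an estimate at scale $\la$, the notation $A\lep B$ means $A\les\la^{C\eta}B$, where $C$ is absolute and in particular independent of $\eta$ and $n$. We take $\eta$ so small that all the losses $C\eta$ that occur are less than $10^{-4}$.

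The first lemma turns the Cauchy problem into a forward problem in $\cC$. As in \cite{LS}, the Coulomb tail is subtracted.

\begin{lem}\label{lem:red}
For $\ep$ small depending on $\cM$, there are $\phi,B,g,I$, smooth on $\{u<1\}$ and supported in $\cC$, with
\begin{equation}\label{eq:sys}
L\phi=N:=g-2iB^\alpha\bar D_\alpha\phi+B^\alpha B_\alpha\phi,\qquad
\Box B_\alpha=-(J_\alpha+I_\alpha),\qquad \pa^\alpha B_\alpha=0 .
\end{equation}
Here $J=\Im(\phi\,\overline{D\phi})$ and $D=\bar D+iB$. The source $g$ is supported in a fixed compact set, with $\|g\|_{C^{n+10}}\les\ep$, and $|Z^{\bk}I|\les\la^{-5}$ on $R_\la$ for $|\bk|\le n+10$. Where $t\ge5$ and $t-r\ge2$, the pair $(a\cdot dx+B,\ \phi/p)$ is gauge equivalent to the original solution.
\end{lem}

\begin{proof}
Let $\tau=t-r$. For $t\ge4$ and $\tau\le2$ we have $\phi=0$ and $F-\bar F=q_0r^{-2}d\tau\wedge dr$. Choose a smooth $\vartheta(\tau)$ equal to $0$ for $\tau\le\frac32$ and to $1$ for $\tau\ge2$, and put $A^c=q_0r^{-1}(1-\vartheta)d\tau$.

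On $t\geq4$ the closed form $F-\bar F-dA^c$ is supported in $\tau\ge\frac32$. It has a potential $B'$ with the same support: take a vector potential at $t=4$ supported in $r\le\frac52$, and impose $B'_t=0$. We use the gauge $A=\bar A+A^c+B'$. Note that $A^c$ vanishes on the support of $\phi$, and that the current of $dA^c$ is $\pm q_0\vartheta'r^{-2}d\tau$.

Now multiply $\phi$ and $B'$ by a cutoff in $t$ that vanishes for $t\le4$ and equals $1$ for $t\ge5$. The new fields satisfy \eqref{MKG} with potential $\bar A+B'$, an additional source $g$ in the scalar equation, and an additional current $I$. For $t\geq5$ we have $g=0$ and $I=\pm q_0\vartheta'r^{-2}d\tau$. On the compact set $\{4\le t\le5,\ \tau\ge\frac32\}$, local well-posedness bounds $g$ by $C\ep$ and $B',I$ by $C$ in $C^{n+12}$.

On $\{t\ge4,\ \tau\ge\frac32\}$ we have $p>1$, $v\ge\tau/\sqrt2>1$ and $|x|^2\le2\sqrt2\,t/p\le4v$. So this set lies in $\cC$. By conformal invariance, the equations keep their form in the metric $-2\,du\,dv+dx^2$ when $\phi,g,I$ are replaced by $p\phi,p^3g,p^2I$. We change the gauge of $\bar A$ to $a\cdot dx$, and then gauge transform by $\Theta=-\Box^{-1}\pa^\alpha B'_\alpha$. With $B=B'+d\Theta$ this gives \eqref{eq:sys}.

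It remains to bound $I=\pm q_0\vartheta'(\tau)(r/p)^{-2}d\tau$ for $t\geq5$. We have
\[
\frac tp=\frac{1+\frac12|x|^2+(1-u)v}{\sqrt2},\qquad
\Big(\frac rp\Big)^2=\Big(\frac tp\Big)^2-2(1-u)v,\qquad
\tau=\frac{2v}{t/p+r/p}.
\]
On the support of $\vartheta'$ we have $\tau\sim1$ and $r\sim t$, so $t/p\sim r/p\sim v$. Hence $\tau$ and $\la^2p/r$ are symbols there, and the bound follows.
\end{proof}

The next lemma says that derivatives cost almost nothing once a high norm is controlled. Fix $\rho\in C_c^\infty((0,\frac1{100}))$ with $\int\rho=1$ and vanishing moments of orders $1,\dots,n$. Let $P$ be convolution with $\la^\eta\rho(\la^\eta\cdot)$ in each of the four coordinates of the $\la$-frame. The values of $Pw$ on $R_\la$ involve only smaller values of $u$ and $v$, with $v\ge\la^2/20$.

\begin{lem}\label{lem:interp}
Suppose $\|w\|_{n-1,\mu}\le K\la$ for all $\mu\le\la$, and let $|\bk|\le n/200$. Then $|Z^{\bk}(w-Pw)|\les K\la^{-18}$ on $R_\la$. Consequently, for each mixed Lebesgue norm used in this paper,
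\[
\|Z^{\bk}w\|_{R_\la}\les\la^{|\bk|\eta}\|w\|_{R_\la\cup R_{\la/2}}+K\la^{-10}.
\]
\end{lem}

\begin{proof}
By Sobolev embedding on unit cubes, the derivatives of $w$ of order $n-4$ are $O(K\la)$. Taylor's formula then bounds $Z^{\bk}(w-Pw)$ by $K\la^{1-\eta(n-4-|\bk|)}\le K\la^{-18}$. The kernel of $Z^{\bk}P$ has $L^1$ norm $O(\la^{|\bk|\eta})$, which gives the second claim.
\end{proof}

We shall also need the Volkov propagator in physical space; compare \cite{BK}, \cite{DP}. For two points $(u,v,x)$ and $(u',v',x')$ with $\Delta u=u-u'>0$, let $\Delta v$, $\Delta x$ be the other differences, and put
\[
\sigma=\Delta v-\frac{|\Delta x|^2}{2\Delta u},\qquad
\langle a\rangle=\frac1{\Delta u}\int_{u'}^ua,\qquad
m=\int_{u'}^u|a-\langle a\rangle|^2 .
\]

\begin{lem}\label{lem:kernel}
Let $w=L^{-1}S$ and $\psi=\int_0^vw\,dv'$. With $J_0$ the Bessel function,
\begin{equation}\label{eq:kernel}
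\psi(u,v,x)=-\frac1{4\pi}\int_{\Delta u>0,\ \sigma>0}\frac{e^{-i\langle a\rangle\cdot\Delta x}}{\Delta u}\,J_0\big(\sqrt{2m\sigma}\big)\,S(u',v',x')\,du'dv'dx'.
\end{equation}
\end{lem}

\begin{proof}
By causality we may assume that $S$ has compact support. Take the Laplace transform in $v$, with variable $z$, and the Fourier transform in $x$, with variable $\xi$. Then
\begin{equation}\label{eq:laplace}
\hat w(u)=-\frac1{2z}\int^u\exp\Big(-\frac1{2z}\int_{u'}^u|\xi+a|^2\Big)\hat S(u')\,du' .
\end{equation}
We have $\int_{u'}^u|\xi+a|^2=\Delta u\,|\xi+\langle a\rangle|^2+m$. Inverting the Gaussian in $\xi$, the transform $\hat\psi=\hat w/z$ has kernel
\[
-\frac{e^{-i\langle a\rangle\cdot\Delta x}}{4\pi\Delta u}\;e^{-z|\Delta x|^2/(2\Delta u)}\;z^{-1}e^{-m/(2z)} .
\]
Finally, $z^{-1}e^{-m/(2z)}$ is the Laplace transform of $J_0(\sqrt{2m\sigma})\mathbf 1_{\sigma>0}$.
\end{proof}

\section{Energy method}\label{sec:energy}

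For any complex function $W$, direct computation gives
\begin{align}
\Re(LW\,\overline{\pa_vW})&=-\pa_u|\pa_vW|^2-\tfrac12\pa_v|\nabla W|^2+\operatorname{div}_x\Re(\nabla W\,\overline{\pa_vW}),\label{eq:idv}\\
\Re(LW\,\overline{\pa_uW})&=-\pa_v|\pa_uW|^2-\tfrac12\pa_u|\nabla W|^2+\operatorname{div}_x\Re(\nabla W\,\overline{\pa_uW})+\Re(\nabla W\cdot\overline{ia'W}).\label{eq:idu}
\end{align}
The plane wave does no work in \eqref{eq:idv}, because $\bar F(\pa_v,\cdot)=0$.

\subsection{The energy of the primitive}

Let $\psi=\int_0^vw\,dv'$ and define
\[
\cF[w](\la)^2=\sup\Big\{\int_{u=u_0,\ v\le h(u_0)}|w|^2\,dvdx+\int_{v=h(u),\ u\le u_0}|h'||w|^2+\tfrac12|\nabla\psi|^2\,dudx\Big\}.
\]
The supremum is over $u_0\le u_*$ and over nonincreasing Lipschitz functions $h\le\la^2$. Taking $h$ constant, or $h=\min(\la^2,c-\la^2u)$, we find
\begin{equation}\label{eq:Fcontrols}
\|w\|_{L^\infty_uL^2(v\le\la^2)}+\la^{-1}\|\nabla\psi\|_{L^2(R_\la)}+\la^{\frac12}\big\||w|+\la^{-1}|\nabla\psi|\big\|_{L^\infty_sL^2(R_\la)}\les\cF[w](\la).
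\end{equation}

\begin{prop}\label{prop:flux}
Let $w=L^{-1}S$ with $S=\pa_vS_1+\nabla\cdot S_2+S_3$. Then, with all norms taken on $v\le\la^2$,
\[
\cF[w](\la)\les\|S_1\|_{L^1_uL^2}+\|S_2\|_{L^1_vL^2}+(\log2\la)^{\frac12}\|S_3\|_{L^2_uL^1}+\la^{-10}\|S_3\|_{L^\infty}.
\]
\end{prop}

\begin{proof}
We have $L\psi=\tilde S:=\int_0^vS\,dv'$. Integrate \eqref{eq:idv}, with $W=\psi$, over $\Omega=\{u\le u_0,\ v\le h(u)\}$. The quantity in braces then equals
\begin{equation}\label{eq:fluxid}
-\Re\int_\Omega\bar w\,\tilde S=-\Re\int_\Omega\overline{\big(\psi(u,h(u),x)-\psi(u,v,x)\big)}\,S .
\end{equation}
By linearity we may treat the three parts of $S$ separately.

If $S=\pa_vS_1$, the left side of \eqref{eq:fluxid} is at most $\cF[w]\,\|S_1\|_{L^1_uL^2}$. If $S=\nabla\cdot S_2$, integrate by parts in $x$ on the right side. This bounds it by $C\cF[w]\,\|S_2\|_{L^1_vL^2}$.

If $S=S_3$, the right side is at most $2\|\psi\|_{L^2_uL^\infty}\|S_3\|_{L^2_uL^1}$. We estimate $\psi$ by \eqref{eq:kernel}, using $|J_0|\le1$. For fixed $u'$, the set where $\sigma>0$ has measure $O(\la^4\Delta u)$ in $(v',x')$. So the part $\Delta u\le\la^{-20}$ contributes $O(\la^{-16}\|S_3\|_{L^\infty})$. On the remaining part Young's inequality in $u$ applies, and
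\[
\|\psi\|_{L^2_uL^\infty}\les\log(2\la)\,\|S_3\|_{L^2_uL^1}+\la^{-16}\|S_3\|_{L^\infty}.
\]
This proves the estimate.
\end{proof}

Identity \eqref{eq:fluxid} also shows that $\cF[w](\la)$ is continuous in $\la$.

\subsection{The $v$-weighted energy estimates}

\begin{prop}\label{prop:weighted}
For $k\le n$,
\[
\|w\|_{k+1,\la}\les\la^\eta\sup_{\mu\le\la}\big(\|w\|_{0,\mu}+\mu\|Lw\|_{k,\mu}\big).
\]
For the flat operator we also have $\|Zw\|_{L^2(R_\la)}\les\la^\eta\|v^{\frac12}\Box w\|_{L^2(v\le\la^2)}$.
\end{prop}

\begin{proof}
Multiply \eqref{eq:idv} by $e^{-u}v^{\gamma+1}$ and \eqref{eq:idu} by $e^{-u}v^\gamma$, and integrate over $\{u\le u_*,\ v\le\la^2\}$. The boundary terms have favorable signs. The Cauchy-Schwarz inequality gives
\begin{align}
\int v^{\gamma+1}|\pa_vW|^2&\les_\gamma\int v^\gamma|\nabla W|^2+v^{\gamma+1}|LW|^2,&&\gamma\in\mathbb{R},\label{eq:wv}\\
\int v^{\gamma-1}|\pa_uW|^2+v^\gamma|\nabla W|^2&\les_\gamma\int v^\gamma|a'|^2|W|^2+v^{\gamma+1}|LW|^2,&&\gamma<0.\label{eq:wu}
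\end{align}
For $a=0$, the choice $W=w$, $\gamma=-\eta$ proves the second claim.

For the first claim, give the derivative $\pa_u^{k_1}\pa_x^{k_2}\pa_v^{k_3}w$ the weight $v^{k_3-k_1-\eta}$. We bound its weighted square integral by induction on the order and, for fixed order, on $k_3$. Let $W$ be such a derivative of order at most $k$, with weight $v^\gamma$. The terms of $[L,\pa_u^{k_1}\pa_x^{k_2}\pa_v^{k_3}]w$ have order at most that of $W$, the same $k_3$, and smaller $k_1$. Their weights are therefore at least $v^{\gamma+1}$, and they are controlled inductively.

If $k_3=0$, then \eqref{eq:wu} controls $\pa_uW$ and $\pa_xW$ with their weights. For any $k_3$, \eqref{eq:wv} controls $\pa_vW$ in terms of $\nabla W$, which has one $v$-derivative fewer. Hence all weighted integrals of order at most $k+1$ are bounded by
\[
\sum_\mu\mu^{-2\eta}\big(\|w\|_{0,\mu}+\mu\|Lw\|_{k,\mu}\big)^2 ,
\]
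and the claim follows.
\end{proof}

\subsection{Local estimates in the boosted frame}

We recall two standard facts. Let $\chi(v)$ be a symbol equal to $0$ for $v\le\la^2/256$ and to $1$ for $v\ge\la^2/64$. Note that $\Box\chi=0$.

First, let $A'$ be any connection, with curvature $F'$ and covariant derivative $D'$. Apply the energy identity with the time translation of the $\la$-frame to $\chi W$. It shows that the energy flux of $W$ through the part in $R_\la$ of a level set of $s$, of a plane $u=\text{const}$, or of a backward light cone is at most a constant times
\begin{equation}\label{eq:local}
\int_{v\le\la^2}\big(|\Box_{A'}(\chi W)|+|F'||\chi W|\big)\,|D'(\chi W)| .
\end{equation}
On a null hypersurface the flux controls the $L^2$ norm of the tangential derivatives.

Second, the Strichartz estimate \cite{KT} states that $\|\Box^{-1}S\|_{L^{r_1}_sL^{r_2}}\les\|S\|_{L^1_sL^2}$ when $\frac1{r_1}+\frac3{r_2}=\frac12$ and $6\le r_2<\infty$. We apply it to $\Box(\chi W)$, extended by zero for $u>u_*$ or $v>\la^2$. This gives
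\begin{equation}\label{eq:strichartz}
\|\chi W\|_{L^{r_1}_sL^{r_2}(v\le\la^2)}\les\la^{\frac12}\|\Box(\chi W)\|_{L^2(v\le\la^2)}.
\end{equation}

\section{Decay estimates for the linear solutions}\label{sec:linear}

We now estimate, at scale $\la$, the wave produced by a source at scale $\mu\le\la$. The proposition applies to every profile, and so also to $a=0$.

\begin{prop}\label{prop:source}
Let $k\in\{n-1,n\}$ and $1\le\mu\le\la$. Let $S$ be smooth on $\{v\le\la^2\}$ and supported in $R_\mu\cap\cC$, with
\[
\mu\|S\|_{k,\mu}+\|S\|_{L^\infty_uL^1}\le K .
\]
Then $w=L^{-1}S$ satisfies, on $R_\la$,
\begin{align}
\|w\|_{L^\infty_uL^2}+\|w\|_{k+1,\la}&\lep K,\label{eq:s1}\\
\|w\|_{L^\infty}&\lep\la^{-\frac12}\|S\|_{L^\infty_uL^1_xL^2_v}+K\la^{-5},\label{eq:s2}\\
\|w\|_{L^\infty}&\lep K\la^{-1}\big(\la^{-\frac12}+(\mu/\la)^{\frac32}\big).\label{eq:s3}
\end{align}
If $a=0$, then in addition
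\begin{equation}\label{eq:s4}
\|Zw\|_{L^2}\lep\min\big(\mu\|S\|_{L^2},\ K\mu/\la\big).
\end{equation}
\end{prop}

\begin{proof}
Sobolev embedding gives $\|S\|_{L^\infty}\les K$. So \eqref{eq:s1} follows from Propositions \ref{prop:flux} and \ref{prop:weighted}. Lemma \ref{lem:interp} at scale $\mu$ gives
\begin{equation}\label{eq:ZS}
\|ZS\|_{L^\infty_uL^1}\les\mu^\eta K .
\end{equation}

\textsl{The kernel bound.} By \eqref{eq:s1} and Lemma \ref{lem:interp}, it suffices to bound $Pw$. Let $P^v$ be the averaging in $v$ alone. It is convolution with $\rho_\kappa=\kappa\rho(\kappa\,\cdot)$, where $\kappa=\la^{\eta-1}$. The other averagings are bounded on $L^\infty$, so it suffices to bound $P^vw=\rho_\kappa'*\psi$ at points with $\la^2/20\le v\le\la^2$.

Let $\mathcal{J}(\sigma)=J_0(\sqrt{2m\sigma})\mathbf 1_{\sigma>0}$. We claim that, uniformly in $m\geq0$,
\begin{equation}\label{eq:Kbound}
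|\rho_\kappa'*\mathcal{J}(\sigma)|\les\kappa(1+\kappa\sigma)^{-\frac12}\mathbf 1_{\sigma>0}.
\end{equation}
This is clear for $\kappa\sigma\le1$. For $\kappa\sigma\ge1$ we use $|J_0(z)|+|J_0'(z)|\les z^{-1/2}$, and put the derivative on either factor. This gives the bound
\[
\min\big(\kappa,(m/\sigma)^{\frac12}\big)(m\sigma)^{-\frac14}\le\kappa^{\frac12}\sigma^{-\frac12},
\]
where we replaced the minimum by the geometric mean. This proves \eqref{eq:Kbound}.

As in Proposition \ref{prop:flux}, the part $\Delta u\le\la^{-20}$ of \eqref{eq:kernel} contributes $O(K\la^{-10})$. Therefore
\begin{equation}\label{eq:Pw}
|P^vw|\les K\la^{-10}+\int_{\Delta u\ge\la^{-20},\ \sigma>0}\frac{\kappa(1+\kappa\sigma)^{-\frac12}}{\Delta u}\,|S|\,du'dv'dx' .
\end{equation}
The Cauchy-Schwarz inequality in $v'$ proves \eqref{eq:s2}. Bounding the numerator by $\kappa$ proves \eqref{eq:s3} when $\mu>\la/8$.

\textsl{Distant sources.} Let $\mu\le\la/8$, so that $\Delta v\sim\la^2$. Put $d=|\Delta x|^2/(2\Delta v)$. Then $\sigma=\Delta v\,(\Delta u-d)/\Delta u$, and the kernel in \eqref{eq:Pw} is at most
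\[
C\kappa^{\frac12}\la^{-1}\,\Delta u^{-\frac12}(\Delta u-d)^{-\frac12}\mathbf 1_{\Delta u>d}.
\]
Divide the range of $\Delta u$ into the intervals $T_l=[l/\mu,(l+1)/\mu]$, $0\le l\le\mu$. By \eqref{eq:ZS} and the fundamental theorem of calculus,
\[
\int\sup_{\Delta u\in T_l}|S|\,dv'dx'\lep K .
\]
Also
\[
\int_{T_l\cap\{\Delta u>\max(d,\la^{-20})\}}\Delta u^{-\frac12}(\Delta u-d)^{-\frac12}\,d\Delta u\les\log(2\la)\,(1+l)^{-\frac12}(1+|l-\mu d|)^{-\frac12}.
\]
On the support of $S$ we have $|x'|\les\mu$ and $v'\le\mu^2$. Hence $\sqrt d=|x|/\sqrt{2v}+O(\mu/\la)$. So $\mu d$ lies in an interval $[c_1,c_2]\subset[0,\infty)$ that does not depend on $(v',x')$ and satisfies $\sqrt{c_2}-\sqrt{c_1}\les\mu^{3/2}/\la$. It follows that
\[
|P^vw|\lep K\la^{-\frac32}\sum_{0\le l\le\mu}(1+l)^{-\frac12}\big(1+\operatorname{dist}(l,[c_1,c_2])\big)^{-\frac12}.
\]
The terms with $l\in[c_1,c_2]$ sum to $O(1+\sqrt{c_2}-\sqrt{c_1})$. The others sum to $O(\log2\la)$, by the Cauchy-Schwarz inequality. This proves \eqref{eq:s3}.

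\textsl{The flat case.} The first bound in \eqref{eq:s4} is in Proposition \ref{prop:weighted}. For the second, use the vector fields
\[
\pa_u,\qquad\Gamma_k=v\pa_k+x_k\pa_u,\qquad\Gamma_0=2v\pa_v+x\cdot\pa_x .
\]
The first two commute with $\Box$, and $[\Box,\Gamma_0]=2\Box$. On $R_\mu\cap\cC$ they are bounded by $\mu Z$, $\mu^2Z$ and $\mu Z$, respectively. Proposition \ref{prop:flux} and \eqref{eq:ZS} therefore give
\[
\|\pa_uw\|_{L^2}+\mu^{-1}\|\Gamma_kw\|_{L^2}+\|\Gamma_0w\|_{L^2}\lep K\mu .
\]
On $R_\la$ we have $|x|\les\la$, $\pa_k=v^{-1}(\Gamma_k-x_k\pa_u)$ and $\pa_v=(2v)^{-1}(\Gamma_0-x\cdot\pa_x)$. This gives $\|Zw\|_{L^2}\lep K\mu/\la$.
\end{proof}

\section{Bootstrap argument}\label{sec:boot}

Let $(\phi,B)$ be as in Lemma \ref{lem:red}. Let $X\in[\ep,1]$ be a constant to be chosen. We assume that for all $\la$ in some interval $[1,\la_1]$,
\begin{gather}
\cF[\phi](\la)\le X(\log2\la)^{\frac12},\qquad\|N\|_{n,\la}\le X\la^{-1},\label{eq:B1}\\
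\|J\|_{n,\la}\le\la^{-1},\qquad\|J\|_{0,\la}\le\la^{-\frac54},\qquad\|J\|_{L^\infty_uL^1(R_\la)}\le\la^{2\eta}.\label{eq:B2}
\end{gather}
The current $I$ satisfies \eqref{eq:B2} up to a constant. Every estimate below at a scale $\la\le\la_1$ uses only the region $v\le\la^2$.

By \eqref{eq:B1}, \eqref{eq:Fcontrols}, Proposition \ref{prop:weighted} and Lemma \ref{lem:interp},
\begin{equation}\label{eq:phi0}
\|\phi\|_{n+1,\la}\lep X,\qquad\|\bar D\phi\|_{L^\infty_uL^2(R_\la)}\les X\la^\eta(\log2\la)^{\frac12}.
\end{equation}
For $|\bk|\le n$ we have $\|L(\chi Z^{\bk}\phi)\|_{L^2}\lep X\la^{-1}$, because $Za$ and $Z\chi$ are $O(\la^{-1})$. So \eqref{eq:local}, with $A'=a\cdot dx$, gives
\begin{equation}\label{eq:phitop}
\|Z^{\bk}\bar D\phi\|_{L^\infty_sL^2(R_\la)}\lep X\la^{-\frac12},\qquad|\bk|\le n .
\end{equation}
The commutator $[Z^{\bk},\bar D]\phi=O(\la^{-1})Z^{<|\bk|}\phi$ is covered here by the trace inequality.

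\subsection{Estimates for the Maxwell field}

\begin{prop}\label{prop:maxwell}
On $R_\la$ we have
\begin{gather}
\|b\|_{n+1,\la}+\|b\|_{L^\infty_uL^2}+\la\|b\|_{L^\infty}+\la\|Zb\|_{L^\infty}\lep1,\label{eq:b1}\\
\|Zb\|_{L^2}+\|\pa_xb\|_{L^\infty_uL^2}+\|\la\pa_vb\|_{L^\infty_uL^2}+\|b\|_{L^\infty_uL^2_vL^\infty_x}\lep\la^{-\frac15},\label{eq:b2}\\
\|Z^{\bk}b\|_{L^2_sL^\infty}\lep\la^{|\bk|\eta-\frac12-\frac15},\qquad|\bk|\le n/200 .\label{eq:b3}
\end{gather}
\end{prop}

\begin{proof}
The wave equation for $B_v$ alone does not give enough decay. We use instead the dilation field $Y=u\pa_u+v\pa_v+x\cdot\pa_x$. The Lorenz condition gives
\[
\Box(Y^\alpha B_\alpha)=-Y^\alpha(J_\alpha+I_\alpha),\qquad vB_v=Y^\alpha B_\alpha-uB_u-x_kB_k .
\]
So on $R_\la$ the components of $b$ are combinations, with symbol coefficients, of $B_k$, $\la^{-1}B_u$ and $\la^{-1}Y^\alpha B_\alpha$. Decompose the sources of these scalars with the $\chi_\mu$. Each scalar is then a sum $\sum_\mu c_\mu\Box^{-1}S_\mu$, where $c_\mu$ is $1$ or $\mu/\la$. Here $S_\mu$ is $\chi_\mu$ times a combination, with symbol coefficients, of the $\mu$-frame components of $J+I$.

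By \eqref{eq:B2}, Proposition \ref{prop:source} applies with $K\lep1$, and $\mu\|S_\mu\|_{L^2}\les\mu^{-1/4}$. There are $O(\log2\la)$ values of $\mu$. So \eqref{eq:s1}, \eqref{eq:s3} and Lemma \ref{lem:interp} give \eqref{eq:b1}. Since
\[
\min(\mu^{-\frac14},\mu/\la)\le\la^{-\frac15},
\]
estimate \eqref{eq:s4} gives $\|Zb\|_{L^2}\lep\la^{-1/5}$.

It follows that $\|\Box(\chi b)\|_{L^2}\lep\la^{-6/5}$. The flux through $u=\text{const}$ is taken with the measure $\la^{-1}dv\,dx$. So \eqref{eq:local} gives the second and third bounds in \eqref{eq:b2}.

Let $r_2=1/\eta$. On a disc of radius $O(\la)$ we have $\|b\|_{L^{r_2}_x}\lep\|\pa_xb\|_{L^2_x}$. The averaging $P$ maps $L^{r_2}_x$ to $L^\infty_x$ with a loss $\la^{C\eta}$, and $b-Pb$ is negligible by Lemma \ref{lem:interp}. This proves the last bound in \eqref{eq:b2}. In the same way, \eqref{eq:b3} follows from \eqref{eq:strichartz}, H\"older's inequality in $s$, and the bound for $Z^{\bk}P$ from $L^{r_2}$ to $L^\infty$.
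\end{proof}

\subsection{Estimates for the scalar field}

Write $\phi=\sum_\mu\phi_\mu$ on $\{v\le\la^2\}$, where $\phi_\mu=L^{-1}(\chi_\mu N)$. We have $N-g=b\cdot\Phi$, with $|\Phi|\les|\bar D\phi|+|b||\phi|$. By \eqref{eq:phi0} and \eqref{eq:b1},
\begin{equation}\label{eq:NL1}
\|\Phi\|_{L^\infty_uL^2(R_\mu)}+\|N\|_{L^\infty_uL^1(R_\mu)}\lep X .
\end{equation}
The $L^1$ bound does not decay in $\mu$. The gain in the next proposition comes from the divergence structure of $N$.

\begin{prop}\label{prop:L2gain}
For $\mu\le\la$ we have $\cF[\phi_\mu](\la)\les X\mu^{-\frac15+C\eta}(\log2\la)^{\frac12}$.
\end{prop}

\begin{proof}
Let $\psi=\int_0^v\phi\,dv'$ and $\tilde N=\int_0^vN\,dv'$. The equation $L\psi=\tilde N$ reads
\[
2\pa_u\phi=\nabla\cdot\nabla\psi-\tilde N .
\]
We use it to remove $\pa_u\phi$ from $N=g+2iB_u\pa_v\phi+2iB_v\pa_u\phi-2iB_k\nabla_k\phi+B^\alpha B_\alpha\phi$. This gives $\chi_\mu N=\pa_v(\chi_\mu N_1)+\nabla\cdot(\chi_\mu N_2)+\chi_\mu N_3-\chi_\mu'N_1$, where
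\begin{align*}
N_1&=2iB_u\phi,\qquad(N_2)_k=-2iB_k\phi+iB_v\nabla_k\psi,\\
N_3&=2i(\pa_kB_k-\pa_vB_u)\phi-i\,\pa_kB_v\nabla_k\psi-iB_v\tilde N+B^\alpha B_\alpha\phi+g .
\end{align*}
In the rest of the proof all norms are on $R_\mu$, and $\lep$ refers to the scale $\mu$.

By \eqref{eq:b3} and \eqref{eq:Fcontrols},
\[
\|N_1\|_{L^1_uL^2}+\|N_2\|_{L^1_vL^2}\les\mu\,\|b\|_{L^2_sL^\infty}\big\||\phi|+\mu^{-1}|\nabla\psi|\big\|_{L^\infty_sL^2}\lep X\mu^{-\frac15}.
\]
By \eqref{eq:b2}, the first two terms of $N_3$ are bounded in $L^2_uL^1$ by
\[
\|Zb\|_{L^2}\|\phi\|_{L^\infty_uL^2}+\|\pa_xb\|_{L^\infty_uL^2}\,\mu^{-1}\|\nabla\psi\|_{L^2}\lep X\mu^{-\frac15}.
\]
Summing \eqref{eq:NL1} over the smaller scales gives $\|\tilde N\|_{L^\infty_{u,v}L^1_x}\lep X$. Hence
\[
\|B_v\tilde N\|_{L^2_uL^1}\lep X\|B_v\|_{L^\infty_uL^1_vL^\infty_x}\les X\|b\|_{L^\infty_uL^2_vL^\infty_x}\lep X\mu^{-\frac15}.
\]
By \eqref{eq:b1}, the terms $B^\alpha B_\alpha\phi$ and $\chi_\mu'N_1$ are $\lep X\mu^{-1}$ in $L^2_uL^1$. The source $g$ is $O(\ep)$ and occurs only for $\mu\les1$. Finally, Sobolev embedding bounds $N_3$ and $\chi_\mu'N_1$ pointwise by $CX\mu^3$. Proposition \ref{prop:flux} completes the proof.
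\end{proof}

\begin{prop}\label{prop:sup}
On $R_\la$ we have
\[
\|\phi\|_{L^\infty}+\|Z\phi\|_{L^\infty}\lep X\la^{-\frac{15}{14}},\qquad
\|\phi\|_{L^4}^2+\|Z\phi\|_{L^4}^2\lep X^2\la^{-\frac{53}{42}}.
\]
\end{prop}

\begin{proof}
On $R_\mu$, the one-dimensional Sobolev inequality and Proposition \ref{prop:maxwell} give, for each $u$,
\[
\|b\|_{L^2_xL^\infty_v}^2\les\mu^{-2}\|b\|_{L^2}^2+\|b\|_{L^2}\|\pa_vb\|_{L^2}\lep\mu^{-\frac65}.
\]
With \eqref{eq:NL1} this yields $\|\chi_\mu N\|_{L^\infty_uL^1_xL^2_v}\lep X\mu^{-3/5}$. By \eqref{eq:B1} and \eqref{eq:NL1}, Proposition \ref{prop:source} applies to $\chi_\mu N$ with $K\lep X$.

Write $\mu=\la^{1-\theta}$. Estimates \eqref{eq:s2} and \eqref{eq:s3}, and Proposition \ref{prop:L2gain}, give on $R_\la$
\[
\|\phi_\mu\|_{L^\infty}\lep X\la^{-e(\theta)},\qquad\|\phi_\mu\|_{L^2}\lep X\la^{-\frac{1-\theta}5},
\]
where
\[
e(\theta)=\begin{cases}\frac12+\frac35(1-\theta),&0\le\theta\le\frac1{21},\\[2pt] 1+\min(\frac12,\frac32\theta),&\frac1{21}\le\theta\le1.\end{cases}
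\]
Both $e(\theta)$ and $e(\theta)+\frac{1-\theta}5$ are smallest at $\theta=\frac1{21}$, where they equal $\frac{15}{14}$ and $\frac{53}{42}$. Now use $\|\phi_\mu\|_{L^4}^2\le\|\phi_\mu\|_{L^2}\|\phi_\mu\|_{L^\infty}$ and sum over $\mu$. The bounds for $Z\phi$ follow from Lemma \ref{lem:interp}.
\end{proof}

\subsection{Improving the bootstrap assumptions}

\begin{prop}\label{prop:improve}
The current $J$ satisfies \eqref{eq:B2} with the right-hand sides multiplied by $CX^2$. Moreover
\[
\|N-g\|_{n,\la}\les X\la^{-1-\frac1{4000}} .
\]
\end{prop}

\begin{proof}
We have $|J|\les|\phi|(|Z\phi|+|\phi|)$, since $a$ and $b$ are bounded. So the bound in $L^\infty_uL^1$ follows from \eqref{eq:phi0}. The bound in $L^2$ follows from Proposition \ref{prop:sup}, because $\frac{53}{42}>\frac54$.

In the $\la$-frame, $R_\la$ is a union of cubes of unit size with bounded overlap. So the Gagliardo-Nirenberg inequality
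\[
\|Z^{\bk}w\|_{L^{2n/l}}\les\|w\|_{L^\infty}^{1-l/n}\|w\|_{n,\la}^{l/n},\qquad|\bk|\le l\le n,
\]
and the resulting Moser product estimate hold uniformly in $\la$. Together with \eqref{eq:phi0}, \eqref{eq:b1} and Proposition \ref{prop:sup}, they give
\[
\|J\|_{n,\la}\lep X^2\la^{-\frac{15}{14}},\qquad\|B^\alpha B_\alpha\phi\|_{n,\la}\lep X\la^{-2}.
\]

It remains to bound $Z^{\bk_1}b\cdot Z^{\bk_2}\bar D\phi$ in $L^2$, where $|\bk_1|+|\bk_2|\le n$. Let $l=|\bk_1|$. If $l\le n/200$, then $l\eta\le\frac1{10}$, and \eqref{eq:b3} and \eqref{eq:phitop} give the bound $\lep X\la^{-1-\frac1{10}}$. If $l>n/200$, the Gagliardo-Nirenberg inequality gives the bound
\[
\big(\|b\|_{L^\infty}\|\bar D\phi\|_{n,\la}\big)^{1-\frac ln}\big(\|b\|_{n,\la}\|\bar D\phi\|_{L^\infty}\big)^{\frac ln}\lep X\la^{-1-\frac l{14n}}\le X\la^{-1-\frac1{2800}}.
\]
The proposition follows from our choice of $\eta$.
\end{proof}

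We can now close the argument. Fix a large $\la_0$. On the bounded region $\{v\le\la_0^2\}$, \eqref{eq:sys} is a semilinear wave system with smooth bounded coefficients. For $g=0$ it has the solution $(0,-\Box^{-1}I)$. So if $\ep$ is small depending on $\la_0$, the standard energy estimate and Gronwall's inequality give
\[
\|\phi\|_{H^{n+5}}\le C(\la_0)\ep,\qquad\|B\|_{H^{n+5}}\le C(\la_0)
\]
on this region, uniformly in $u_*$. Hence, for $\la\le\la_0$, \eqref{eq:B1} holds with $C(\la_0)\ep$ in place of $X$, and \eqref{eq:B2} holds with an extra factor $C(\la_0)\ep^2$.

For $\la_0\le\la\le\la_1$, use this bound and Proposition \ref{prop:flux} for the pieces with $\mu\le\la_0$. Use Proposition \ref{prop:L2gain} for the other pieces. If $\la_0$ is large, $R_\la$ does not meet the support of $g$, and we obtain
\[
\cF[\phi](\la)\le\big(C(\la_0)\ep+CX\la_0^{-\frac16}\big)(\log2\la)^{\frac12},\qquad
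\|N\|_{n,\la}\le CX\la_0^{-\frac1{4000}}\la^{-1}.
\]
Here $C$ does not depend on $\la_0$. We first choose $\la_0$ large, then take $X$ to be a large multiple of $C(\la_0)\ep$, and finally take $\ep$ small. With Proposition \ref{prop:improve}, this improves \eqref{eq:B1} and \eqref{eq:B2} by a factor $\frac12$. The quantities involved are continuous in $\la$. Therefore all the estimates of this section hold for every $\la\ge1$ and every $u_*<1$, with $X\les\ep$.

\subsection{Pointwise bound for the Maxwell field}

Estimate \eqref{eq:b1} only shows that $\tilde F=dB$ is bounded, up to a small loss, in the original coordinates. To obtain decay we use the null structure on backward cones found by Eardley-Moncrief \cite{EM}.

\begin{prop}\label{prop:F}
On $R_\la$ we have $|\tilde F|\lep\la^{-\frac{25}{24}}$.
\end{prop}

\begin{proof}
Let $\mathcal I=J+I$. Then
\[
\Box\tilde F=-d\mathcal I,\qquad\Box(Y^\alpha\tilde F_{\alpha k})=-Y^\alpha(d\mathcal I)_{\alpha k}-2\mathcal I_k .
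\]
On $R_\la$ the components of $\tilde F$ are combinations, with symbol coefficients, of $\tilde F_{12}$, $\tilde F_{uv}$, $\la^{-1}\tilde F_{uk}$ and $\la^{-1}Y^\alpha\tilde F_{\alpha k}$. As in Proposition \ref{prop:maxwell}, it suffices to bound $\Box^{-1}S_\mu$. Now $S_\mu$ is $\chi_\mu$ times a combination, with symbol coefficients, of the $\mu$-frame components of $d\mathcal I$ and $\mu^{-1}\mathcal I$.

Write $\mu=\la^{1-\theta}$. By \eqref{eq:B2} and Lemma \ref{lem:interp}, Proposition \ref{prop:source} applies with $k=n-1$ and $K\lep1$. For $\theta\ge\frac1{36}$, \eqref{eq:s3} gives the required bound.

For $\theta\le\frac1{36}$ we use Kirchhoff's formula in the $\mu$-frame. Let $\Sigma$ be the part in $R_\mu\cap\cC$ of the backward cone from the given point. Let $\varrho$ be the spatial distance to the vertex, and $d\Sigma=\varrho^2d\varrho\,d\omega$. Since $\Sigma$ has diameter $O(\mu)$,
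\[
|\Box^{-1}S_\mu|\les\int_\Sigma\frac{|S_\mu|}\varrho\,d\Sigma,\qquad
\int_\Sigma\frac{d\Sigma}\varrho\les\mu^2,\qquad\int_\Sigma\frac{d\Sigma}{\varrho^2}\les\mu .
\]
With $F=\bar F+\tilde F$ we have
\[
(dJ)_{\alpha\beta}=2\Im(D_\alpha\phi\,\overline{D_\beta\phi})-F_{\alpha\beta}|\phi|^2 .
\]
By \eqref{eq:b1}, $|F|\lep\mu^{-1}$. So Proposition \ref{prop:sup} bounds $F|\phi|^2$, $\mu^{-1}\mathcal I$ and $dI$ by $\lep\mu^{-3-\frac17}$. These terms contribute $\lep\mu^{-\frac87}$.

The remaining term is antisymmetric. It is therefore bounded by $|D\phi||D_{\rm tan}\phi|$, where $D_{\rm tan}$ denotes the derivatives tangent to $\Sigma$. Apply \eqref{eq:local} with the full connection, for which $\Box_A\phi=g$. This gives $\int_\Sigma|D_{\rm tan}\phi|^2d\Sigma\lep\mu^{-1}$. By the Cauchy-Schwarz inequality, the contribution of this term is
\[
\lep\|D\phi\|_{L^\infty(R_\mu)}\,\mu^{\frac12}\mu^{-\frac12}\lep\mu^{-\frac{15}{14}}\le\la^{-\frac{25}{24}}.
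\]
Summing over $\mu$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

In the region of the theorem we have $p\sim p_+$ and $v\sim v_+$. The original scalar field is $\phi/p$, and $F-\bar F=\tilde F$. The original null derivatives are
\[
\pa_q=\pa_v,\qquad\pa_{y'}=p^{-1}\pa_x-x\pa_v,\qquad\pa_p=p^{-2}\pa_u-p^{-1}x\cdot\pa_x+\tfrac12|x|^2\pa_v .
\]
Take $\la^2=v$. In the $\la$-frame the first two vectors have length $O(1)$, and the last has length $O(\la)$. Every term that is not a multiple of $\pa_v$ carries a factor $p^{-1}$. So the original components of $F-\bar F$ are $O(p^{-1}\la|\tilde F|)$. Propositions \ref{prop:sup} and \ref{prop:F} now give \eqref{eq:main}, because $\delta<\frac1{48}$.

For the rest of the paper $\phi$ denotes the original scalar field. The integral of $|\phi|^2$ over a plane $p=\text{const}$ is unchanged by the conformal map, and $v\le q$. So \eqref{eq:B1} gives
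\begin{equation}\label{eq:L2orig}
\int_{p=p_0,\ 5\le t\le T}|\phi|^2\,dq\,dy'\les\ep^2\log T\qquad\text{for all }p_0.
\end{equation}
The sum of the energy momentum tensors of $F-\bar F$ and $\phi$ has divergence $\pm\bar F_{\alpha\beta}J^\beta$. Put
\[
W=\int_{5\le t\le T}|f(p)|\,|\phi|\,|D_{y'}\phi|\,dt\,dy .
\]
The energy identity bounds $\cE(T)$ by $C(\cE(5)+W)$. It gives the same bound for the flux through each plane $p=p_0$ up to time $T$, and this flux controls $\int|D_{y'}\phi|^2dq\,dy'$. Since $f$ is integrable, \eqref{eq:L2orig} yields
\[
W\les\ep(\log T)^{\frac12}\big(\cE(5)+W\big)^{\frac12}.
\]
Hence $W\les\cE(5)+\ep^2\log T$. Undoing the time translation proves the energy bound. \qed

\subsection{Proof of Theorem \ref{thm:log}}

Here $q_0=0$ and $\ep\sim\epsilon$. In Lemma \ref{lem:red}, $B'$, $I$ and $\Theta$ are $O(\epsilon^2)$ for $4\le t\le5$, and $I=0$ for $t\geq5$. By Proposition \ref{prop:improve}, $J+I$ satisfies \eqref{eq:B2} with an extra factor $C\epsilon^2$. The proof of Proposition \ref{prop:maxwell} is linear in $J+I$, so all the bounds for $b$ gain this factor. Every term of $N-g$ in the proof of Proposition \ref{prop:L2gain} contains $B$. Therefore
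\begin{equation}\label{eq:close}
\cF[L^{-1}(N-g)](\la)\les\epsilon^3(\log2\la)^{\frac12}.
\end{equation}

We return to the original coordinates and use the background gauge $a_0(p)\cdot dy'$, where $a_0=-\int_{-\infty}^pf$. There are $p_1<p_2$ such that $g$ is supported in $p<p_1$ and $f$ in $p_1<p<p_2$. Put $a_\infty=a_0(p_2)\neq0$. Let $w$ be the retarded solution of the linearized scalar equation with source $g$. Integrating the cutoff equation gives $|\int g|=\epsilon|\int\varphi|+O(\epsilon^3)$.

For small $\gamma>0$, let $\|\cdot\|_\gamma$ be the $L^2$ norm on $\{p=p_2\}$ with weight $e^{-2\gamma q}$, and $\langle\cdot,\cdot\rangle_\gamma$ the inner product. By \eqref{eq:L2orig} and \eqref{eq:close},
\[
\|\phi\|_\gamma\les\epsilon|\log\gamma|^{\frac12},\qquad\|\phi-w\|_\gamma\les\epsilon^3|\log\gamma|^{\frac12}.
\]
Formula \eqref{eq:laplace} holds in the coordinates $(p,q,y')$. With $z=\gamma+i\omega$ it gives
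\[
\hat w(p_2)=-\frac1{2z}\exp\Big(-\frac1{2z}\int_{p_1}^{p_2}|\xi+a_0|^2\Big)\int e^{-(p_1-p)|\xi|^2/(2z)}\hat g(p)\,dp .
\]
The first exponential has modulus at most $1$. So $\|\pa_{y'}w\|_\gamma$ is bounded by the energy flux of $w$ through $p=p_1$, which gives $\|\pa_{y'}w\|_\gamma\les\epsilon$.

Let $c_0$ be a small constant, and consider $\sqrt\gamma\le\omega\le c_0$ and $|\xi|^2\le c_0\omega$. There $\Re z^{-1}\le1$, so the first exponential is bounded below. The last integral equals $\int g+O(c_0\epsilon)$. By Plancherel's theorem,
\[
\|w\|_\gamma^2\gtrsim\epsilon^2\int_{\sqrt\gamma}^{c_0}\frac{d\omega}\omega\gtrsim\epsilon^2|\log\gamma| .
\]
On $p=p_2$ we have $D_{y'}=\pa_{y'}+ia_\infty+O(\epsilon^2)$. Integrating by parts in $y'$,
\[
|\langle D_{y'}\phi,w\rangle_\gamma|\ge|a_\infty|\,\|w\|_\gamma^2-C\epsilon^4|\log\gamma|-C\epsilon^2|\log\gamma|^{\frac12}.
\]
So $\|D_{y'}\phi\|_\gamma^2\gtrsim\epsilon^2|\log\gamma|$ when $\epsilon$ and $\gamma$ are small.

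Let $\Psi(\Lambda)=\int_{p=p_2,\ q\le\Lambda}|D_{y'}\phi|^2dq\,dy'$. This function is nondecreasing, and $\Psi(\Lambda)\les\epsilon^2\log(2+\Lambda)$ by the proof of Theorem \ref{thm:main}. Take $\gamma=\Lambda^{-1/2}$. Then, as $\Lambda\to\infty$,
\[
\epsilon^2\log\Lambda\les\|D_{y'}\phi\|_\gamma^2=\int_0^\infty2\gamma e^{-2\gamma q}\,\Psi(q)\,dq\le\Psi(\Lambda)+o(1).
\]
The plane wave vanishes for $p\ge p_2$, so the energy of the perturbation is conserved there. Hence $\cE(t)\gtrsim\Psi(\sqrt2\,t-p_2)\gtrsim\epsilon^2\log t$ for large $t$. \qed

\end{document}
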